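\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,dsfont}
\usepackage[most]{tcolorbox}
\usepackage[authoryear,round]{natbib}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}
\allowdisplaybreaks

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtcolorbox{algobox}{breakable,colback=white,colframe=black!65,boxrule=0.6pt,arc=0pt}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\epsilon}
\newcommand{\opt}{\mathrm{OPT}}
\newcommand{\ind}{\mathds{1}}
\newcommand{\Hist}{\mathcal H}
\newcommand{\nxt}{\mathrm{next}}
\newcommand{\clip}{\mathrm{clip}}
\newcommand{\Ylow}{\underline{Y}}

\title{\textbf{A Fully Polynomial Approximation Scheme for\\Periodic-Review Stochastic Inventory Control}}
\author{Claude}
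\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent For periodic-review inventory control with arbitrarily correlated demands and evolving forecasts, Segev (2026) recently improved the factor $2$ of Levi, P\'al, Roundy, and Shmoys (2007) to $\frac{e}{e-1}$. He asked whether this factor can be surpassed, or whether it is the limit of his oracle model.

\medskip\noindent We settle both questions. A policy that can simulate future demands and forecasts can come within factor $1+\eps$ of the fully adaptive optimum, in time polynomial in the horizon, in $1/\eps$, and in the logarithm of the demand bound. With a plain simulator, the running time also depends polynomially on the spread of the cost rates, as it must; with event-conditioned sampling and exact probabilities, it does not depend on the rates. In Segev's model, where only observed histories can be queried, the best factor for $n$ ordering periods is exactly $1/(1-(1-\frac1n)^n)<\frac{e}{e-1}$.

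\medskip\noindent The main ingredient is an algorithm that solves any optimal stopping problem with bounded rewards to additive error $\eps$, from a simulator, in time polynomial in both the horizon and $1/\eps$. Earlier schemes for this problem are exponential in $1/\eps$.
\end{abstract}

\newpage
\tableofcontents
\newpage

\section{Introduction}\label{sec:intro}

A firm that replenishes its stock every period has to weigh the cost of carrying an extra unit against the cost of being short of it. When demands are correlated and forecasts keep changing, it also has to weigh what it may learn by waiting. The dynamic program that makes these comparisons has one state for every possible history, and is far too large to solve. It is therefore natural to ask how much of the optimal policy's performance can be recovered in polynomial time.

\paragraph{Constant-factor guarantees.} Without assumptions on the demand process, the answers so far have been constant factors. The dual-balancing policy of \citet{lprs2007} costs at most twice the optimum. \citet{segev2026} viewed the purchase of each unit as a stopping problem with supermartingale prices, and lowered the factor to $\frac e{e-1}\approx1.582$ by extending the random threshold rule of \citet{matzamos2023}. Both policies react to the current forecast, and neither examines how this forecast could change.

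\paragraph{Informal contributions.} We show that this last point is the only obstacle. Given the ability to simulate demands and forecasts, the problem admits a fully polynomial approximation scheme. Without it, we determine the best factor for every horizon. This factor is always strictly below $\frac e{e-1}$, and tends to $\frac{e}{e-1}$ as the horizon grows.

\paragraph{Outline.} Section~\ref{subsec:model} defines the model and the forms of access we consider. Section~\ref{subsec:related} discusses earlier work, and Section~\ref{subsec:contributions} states our results and explains the ideas behind them.

\subsection{Model formulation}\label{subsec:model}

\paragraph{Demand, policies, and costs.} We follow the model and notation of \citet{segev2026}. A single item has integer demands $D_1,\ldots,D_T\ge0$, with partial sums $D_{[t]}$ and a known bound $D_{[T]}\le M$. The history $\Hist_t$ at the start of period $t$ consists of past demands and the signals received so far. Demands and signals are exogenous and otherwise arbitrary. In period $t$, a policy $P$ orders an integer quantity $Q_t\ge0$, based on $\Hist_t$ and on independent randomness. Orders take $L$ periods to arrive, so there are $n=T-L\ge1$ useful ordering periods. The system starts empty and unmet demand is backlogged. With deterministic rates $h_t,p_t\ge0$, the total cost is
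\[
F(P)~=~\sum_{t\in[T]}\Big(h_t\,[Q_{[t-L]}-D_{[t]}]^+ + p_t\,[D_{[t]}-Q_{[t-L]}]^+\Big).
\]
The benchmark $\opt$ is the infimum of $\E[F(P)]$ over all such policies. We may assume that $Q_{[n]}\le M$. Throughout, $x^+=\max\{x,0\}$ and $x^-=\max\{-x,0\}$.

\paragraph{Access to the demand process.} Let $H_{s,r}(u)=\Pr[D_{[r]}<u\mid\Hist_s]$. We distinguish three forms of access.
\begin{itemize}
\item The \emph{observed-history oracle} of \citet{segev2026} returns $H_{s,r}(u)$, but only at histories that the policy has actually experienced.
\item A \emph{simulator} takes any history, real or simulated, and returns an independent sample of the remaining demands and signals from their conditional law. This is the access assumed by \citet{chengoldberg2026}.
\item A \emph{conditioned simulator} takes any history $\Hist_s$ and a pair $(r,u)$. It returns $H_{s,r}(u)$ and, if this value is positive, an independent sample of the future conditional on $D_{[r]}<u$.
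\end{itemize}
An oracle call, an exact arithmetic operation, and a uniform or exponential random draw each count as one operation. Running times of randomized procedures are in expectation.

\subsection{Directly related work and motivating questions}\label{subsec:related}

\paragraph{Inventory control.} Our starting point is the marginal cost accounting of \citet{lprs2007}, in the unit-by-unit form given by \citet{segev2026}; see also the single-unit decomposition of \citet{unit2008}. For independent demands, \citet{halman2009} gave a fully polynomial scheme and \citet{sampling2007} gave sampling-based policies. Both rely on the inventory position being a sufficient state, which fails under general correlations.

\paragraph{Optimal stopping from a simulator.} For rewards in $[0,1]$ and horizon $T$, \citet{chengoldberg2026} obtained additive error $\eps$ in time $\exp(O(\eps^{-2}))\cdot T^{O(1/\eps)}$. More recently, \citet{amani2026} obtained a multiplicative $(1-\eps)$-approximation for unbounded rewards, using probability and value oracles, in time $\mathrm{poly}(|\mathcal I|^{\log^*|\mathcal I|+1/\eps}(1/\eps)^{1/\eps^2})$ for input size $|\mathcal I|$. Both methods nest conditional expectations to depth at least of order $1/\eps$. We are not aware of an earlier algorithm that is polynomial in both $T$ and $1/\eps$.

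\paragraph{Borrowed tools.} Stopping at Poisson times is due to \citet{dupuiswang2002}, and its relation to penalized backward equations is developed by \citet{liang2015}. We sample such times by thinning \citep{lewisshedler1979}. Our variance reduction is a form of multilevel Monte Carlo \citep{giles2008}, which \citet{belomestny2015} applied to policy iteration for stopping. Reweighting paths so that rare costly ones are not missed is also a step of \citet{amani2026}. Finally, $1/(1-(1-\frac1n)^n)$ is the classical ratio for discrete ski rental \citep{karlin1994}, and \citet{matzamos2023} used ski rental to show that $\frac e{e-1}$ is tight for abstract supermartingale stopping.

\paragraph{Motivating questions.} The first two questions below are posed in the concluding section of \citet{segev2026}. The third arises when one tries to answer the first.
\begin{itemize}
\item \emph{Performance guarantees}: Can a polynomial-time policy beat $\frac e{e-1}$ under general correlations, and by how much?
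\item \emph{Limits of the oracle}: What is the best factor attainable with the observed-history oracle?
\item \emph{Dependence on accuracy}: Is an exponential dependence on $1/\eps$ inherent in optimal stopping?
\end{itemize}

\subsection{Main contributions and technical ideas}\label{subsec:contributions}

\begin{theorem}\label{thm:main}
For every $\eps\in(0,1]$, there is a policy with expected cost at most $(1+\eps)\cdot\opt$ in each of the following settings.
\begin{enumerate}
\item[(a)] Given only a simulator, when all rates are positive and $\chi$ is the ratio of the largest to the smallest, the policy runs in time $\mathrm{poly}(T,\chi,\frac1\eps,\log M)$.
\item[(b)] Given a conditioned simulator, for arbitrary nonnegative rates, the policy runs in time $\mathrm{poly}(T,\frac1\eps,\log M)$.
\end{enumerate}
\end{theorem}

The degree of these polynomials is an absolute constant, but our proof makes it very large, and we do not claim that the policies are practical. Section~\ref{subsec:tight} shows that a polynomial dependence on $\chi$ is necessary in~(a). Both settings use access that \citet{segev2026} does not assume. The next theorem shows that some additional access is necessary, and improves his guarantee within his own model.

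\begin{theorem}\label{thm:oracle}
Let $\lambda_n=1/(1-(1-\frac1n)^n)$. With the observed-history oracle, there is a policy with expected cost at most $\lambda_n\cdot\opt$ that uses $O(T^3\log M)$ operations. For every $n$, no policy with this oracle guarantees a smaller factor, whatever its running time.
\end{theorem}

Theorem~\ref{thm:main} rests on a fully polynomial algorithm for general optimal stopping (Theorem~\ref{thm:stopping}), which is built from three ideas.

\paragraph{Main idea 1: Two kinds of error.} We allow an additive error $\eta$, and separately a tax $\kappa$ per unit of waiting time. A problem with tolerances $(\eta,\kappa)$ is reduced to problems with a smaller $\eta$ but a larger $\kappa$, and to problems with a smaller $\kappa$ but a much larger $\eta$. In both cases the product $\eta\kappa^3$ at least doubles, so the recursion has logarithmic depth.

\paragraph{Main idea 2: Few stopping opportunities.} The subproblems with larger $\kappa$ supply a Poisson process of times at which stopping is allowed. Restricting to these times loses little. Moreover, a near-optimal rule meets only a constant number of them, unless it waits long enough for the tax to cover a coarse estimate of the remainder. Hence, a constant number of Bellman steps suffices. The resulting estimates are then used to thin the process for the next level.

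\paragraph{Main idea 3: Few samples per step.} The subproblems with larger $\eta$ supply a control variate. Each Bellman step then averages a constant number of samples instead of $1/\eta^2$. Logarithmic depth, with a branching factor that is effectively constant, gives polynomial time.

\section{Marginal Cost Accounting and the Stopping Reduction}\label{sec:accounting}

This section reduces inventory control to approximate decisions in single-unit stopping problems. Section~\ref{subsec:charges} recalls the accounting identities, and Section~\ref{subsec:regret} gives a one-period condition for near-optimality.

\subsection{Unit charges}\label{subsec:charges}

For a label $u\in[M]$ and a period $t\in[n]$, let
\[
\alpha_t(u)=\sum_{r=t+L}^T h_rH_{t,r}(u),\qquad \beta_t(u)=p_{t+L}\,(1-H_{t,t+L}(u)),
\]
and let $\alpha_{n+1}(u)=0$. The price $\alpha_t(u)$ is nondecreasing in $u$, and the waiting charge $\beta_t(u)$ is nonincreasing in $u$. Let $S_P(u)$ be the first period with $Q_{[t]}\ge u$, or $n+1$ if there is none. We use the following two facts.

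\begin{lemma}[{\citealp[Lemmas 2.1 and 2.2]{segev2026}}]\label{lem:segev}
There is a constant $K_0\ge0$ such that, for every policy $P$,
\[
\E[F(P)]~=~K_0+\sum_{u\in[M]}\E\Big[\alpha_{S_P(u)}(u)+\sum_{t<S_P(u)}\beta_t(u)\Big].
\]
Moreover, $\alpha_t(u)-\E[\alpha_{t+1}(u)\mid\Hist_t]=h_{t+L}H_{t,t+L}(u)$ for all $t\in[n]$.
\end{lemma}

We omit $u$ when it is fixed. The optimal cost-to-go of a unit is $V_t=\min\{\alpha_t,\beta_t+\E[V_{t+1}\mid\Hist_t]\}$, with $V_{n+1}=0$. Thus, $\opt\ge K_0+\sum_u\E[V_1(u)]$. Define
\[
C_t=h_{t+L}\ind\{D_{[t+L]}<u\}-p_{t+L}\ind\{D_{[t+L]}\ge u\},\qquad c_t=\E[C_t\mid\Hist_t]=h_{t+L}H_{t,t+L}-\beta_t .
\]
By Lemma~\ref{lem:segev}, the regret $Y_t=\alpha_t-V_t$ of ordering and the regret $W_t=\beta_t+\E[V_{t+1}\mid\Hist_t]-V_t$ of waiting satisfy
\begin{equation}\label{eq:regrets}
Y_t=\big(c_t+\E[Y_{t+1}\mid\Hist_t]\big)^+,\qquad W_t=\big(c_t+\E[Y_{t+1}\mid\Hist_t]\big)^- .
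\end{equation}
Since $c_t(u)$ is nondecreasing in $u$, backward induction shows that $Y_t(u)$ is as well. The definitions also give
\begin{equation}\label{eq:facts}
V_t\ge\min\{\alpha_t,\beta_t\},\qquad Y_t\le\alpha_t\ind\{\alpha_t>\beta_t\},\qquad W_t\le\beta_t\ind\{c_t<0,\ V_t=\alpha_t\}.
\end{equation}

\subsection{Target-level policies}\label{subsec:regret}

A \emph{target-level policy} draws $B_t\in\{0,\ldots,M\}$ using $\Hist_t$ and fresh randomness, and sets $Q_{[t]}=\max\{Q_{[t-1]},B_t\}$. Unit $u$ is then ordered in the first period with $B_t\ge u$.

\begin{lemma}\label{lem:target}
Let $\gamma=\frac{\eps}{2n}$. A target-level policy has expected cost at most $(1+\eps)\cdot\opt$ if, at every history and for every label $u$,
\begin{equation}\label{eq:target}
Y_t(u)\Pr[B_t\ge u\mid\Hist_t]+W_t(u)\Pr[B_t<u\mid\Hist_t]~\le~\gamma V_t(u).
\end{equation}
\end{lemma}
\begin{proof}
Let $U_t$ be the policy's cost-to-go for unit $u$ when it has not yet been ordered, and let $\pi=\Pr[B_t\ge u\mid\Hist_t]$. If $U_{t+1}\le(1+\gamma)^{n-t}V_{t+1}$, then
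\[
U_t=\pi\alpha_t+(1-\pi)(\beta_t+\E[U_{t+1}\mid\Hist_t])\le(1+\gamma)^{n-t}\big(V_t+\pi Y_t+(1-\pi)W_t\big)\le(1+\gamma)^{n-t+1}V_t .
\]
By induction, $U_1\le e^{\eps/2}V_1\le(1+\eps)V_1$. Now sum over $u$ and apply Lemma~\ref{lem:segev}.
\end{proof}

\section{The Fully Polynomial Stopping Theorem}\label{sec:stopping}

This section concerns general optimal stopping, and its notation is independent of the inventory model. Section~\ref{subsec:stopproblem} states the result. Section~\ref{subsec:poisson} introduces Poisson stopping opportunities and the objects that our recursion builds, and Section~\ref{subsec:construction} gives the construction. Section~\ref{subsec:overview} outlines the analysis, whose details are in Sections~\ref{subsec:proofcv}--\ref{subsec:prooftime}.

\subsection{The stopping problem and main finding}\label{subsec:stopproblem}

A random path is revealed over $n$ periods, with histories $\Hist_1,\ldots,\Hist_n$, and we have a simulator for it. The increments $C_1,\ldots,C_n\in[-1,1]$ are given functions of the path, and $c_k=\E[C_k\mid\Hist_k]$. Let $Y_{n+1}=0$ and $Y_k=(c_k+\E[Y_{k+1}\mid\Hist_k])^+$. That is, $Y_k$ is the maximum of $\E[\sum_{k\le j<S}C_j\mid\Hist_k]$ over stopping times $S\ge k$.

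\begin{theorem}\label{thm:stopping}
Given a history $\Hist_k$ and $\eps\in(0,1)$, one can compute an estimate $\hat Y$ with $\E|\hat Y-Y_k|\le\eps n$, using $\eps^{-O(1)}$ simulator calls and $n\cdot\eps^{-O(1)}$ operations, up to constant factors.
\end{theorem}

By Markov's inequality and taking medians, we can therefore estimate $Y_k$ within any $\zeta>0$, with failure probability $\delta$, in time $\mathrm{poly}(n,\frac1\zeta,\log\frac1\delta)$.

\paragraph{Consequences for optimal stopping.} For adapted rewards $G_1,\ldots,G_n\in[0,1]$, take $C_k=G_{k+1}-G_k$ and $C_n=0$, so that the optimal value is $G_k+Y_k$. In each period, estimate $Y_k$ within $\frac\eps4$ with failure probability $\frac{\eps}{2n}$, and stop if the estimate is at most $\frac\eps4$. An accurate estimate never makes us continue wrongly, and it makes us stop only at a loss of at most $\frac\eps2$. This rule is thus $\eps$-optimal, and it runs in time $\mathrm{poly}(n,\frac1\eps)$.

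The same rule gives a fully polynomial scheme in the model of \citet{amani2026}. There, rewards $X_k\ge0$ have an explicit finite support, and oracles return one-step probabilities and $U_k=\E[\max_jX_j\mid\Hist_k]>0$, with $U_0=\E[\max_j X_j]$. Multiplying the one-step probabilities by $U_{k+1}/U_k$ defines a law that we can simulate, and $\E[X_S]/U_0$ is the mean of $X_S/U_S\in[0,1]$ under this law. Since the optimum is at least $U_0/n$, additive error $\eps/n$ suffices.

\paragraph{Continuous time and taxes.} Let period $k$ occupy the interval $[\frac{k-1}n,\frac kn)$, on which the history is $\Hist_k$, $c=c_k$, and $C=C_k$. We write $\E_t$ for expectation given the history at time $t\in[0,1]$, and omit the time differential in integrals. Stopping times take values in $[t,1]$ and may use randomness independent of the path. For a \emph{tax} $\theta\ge0$, let
\[
Y^\theta_t~=~\sup_{\tau\ge t}\ \E_t\int_t^\tau(c-\theta).
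\]
Within a period, no information arrives and the reward is linear in time, so $Y^0_{(k-1)/n}=Y_k/n$. The value $Y^\theta\in[0,1]$ is nonincreasing in $\theta$, vanishes for $\theta\ge1$, and satisfies $Y^\theta\ge Y^0-\theta$. By dynamic programming,
\begin{equation}\label{eq:dp}
\E_t\Big[\int_t^\tau(c-\theta)+Y^\theta_\tau\Big]~\le~Y^\theta_t\qquad\text{for all }\tau\ge t.
\end{equation}
Inequalities between processes are meant at all times and histories. All value functions and estimators are $0$ at time $1$.

\subsection{Stopping opportunities and solvers}\label{subsec:poisson}

An \emph{intensity} is a bounded measurable function $w\ge0$ of the time and the current history. Given the path, its \emph{points} form a Poisson process with rate $w$. When no point with a required property exists, ``the first such point'' means time $1$. Let $Z=Z^{w,\theta}$ be the solution of
\[
Z_t~=~\E_t\int_t^1(c-\theta+wZ^-).
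\]
It exists and is unique: going backwards one period at a time, this is an ordinary differential equation with a Lipschitz right-hand side. By optional sampling,
\begin{equation}\label{eq:Z}
Z_t~=~\E_t\Big[\int_t^\tau(c-\theta+wZ^-)+Z_\tau\Big]\qquad\text{for all }\tau\ge t .
\end{equation}
We call $w$ \emph{$(\eta,\theta)$-safe} if $Z^{w,\theta}\ge-\eta$.

\begin{lemma}\label{lem:poisson}
Let $Z=Z^{w,\theta}$.
\begin{enumerate}
\item[(a)] If $\sigma$ is the first point after $t$, then $Z_t=\E_t[\int_t^\sigma(c-\theta)+Z_\sigma^+]$.
\item[(b)] $Z_t$ is the maximum of $\E_t\int_t^\tau(c-\theta)$ over rules that stop only at points after $t$ or at time $1$. It is attained at the first point with $Z<0$. In particular, $Z\le Y^\theta$.
\item[(c)] If $w$ is $(\eta,\theta)$-safe, then $Z\ge Y^\theta-\eta$, and every $w'\ge w$ is $(\eta,\theta')$-safe for all $\theta'\le\theta$.
\item[(d)] If $w$ is $(\eta,\theta)$-safe and $\eta'w'\ge wZ^-$, then $w'$ is $(\eta+\eta',\theta)$-safe.
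\end{enumerate}
\end{lemma}
\begin{proof}
Let $\tau$ be a rule as in (b). By the compensation formula, $\E_t\int_t^\tau wZ^-$ is the expected sum of $Z^-$ over the points in $(t,\tau]$. So \eqref{eq:Z} gives $Z_t\ge\E_t[\int_t^\tau(c-\theta)+Z_\tau^+]$, with equality if $Z\ge0$ at all points before $\tau$. This proves (a) and (b).

For (c), equation \eqref{eq:Z} gives $\E_t\int_t^\tau(c-\theta)\le Z_t-\E_tZ_\tau\le Z_t+\eta$ for every stopping time $\tau$. The second claim follows from (b), since adding points or lowering the tax cannot hurt.

For (d), let $\tau$ be the first point of $w'$ after $t$ at which $Z<0$. Then $Z_\tau\le0$, and $\E_t\int_t^\tau wZ^-\le\eta'\,\E_t\int_t^\tau w'\ind\{Z<0\}\le\eta'$ by the compensation formula. Hence \eqref{eq:Z} gives $\E_t\int_t^\tau(c-\theta)\ge-\eta-\eta'$, and we apply (b) to $w'$.
\end{proof}

\paragraph{Solvers.} For $\kappa>0$ and $\tau\ge t$, define the taxed regret
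\begin{equation}\label{eq:R}
R_t^{\theta,\kappa}(\tau)~=~Y_t^\theta-\E_t\int_t^\tau(c-\theta-\kappa)~\ge~\kappa\,\E_t[\tau-t].
\end{equation}
An \emph{$(\eta,\kappa,\theta)$-solver} consists of two randomized routines. Its \emph{estimator} takes a time $t$ and the history at $t$, and returns a number $\hat Y$. Its \emph{sampler} takes a full path and a time $t$, and returns the first point after $t$ of some intensity $v$. We require the following properties.
\begin{itemize}
\item \emph{Accuracy}: $\E(Y_t^{\theta+\kappa}-\hat Y)^+\le\eta$ and $\E(\hat Y-Y_t^\theta)^+\le\eta$.
\item \emph{Safety}: $v$ is $(\eta,\theta)$-safe.
\item \emph{Sparsity}: $\eta\,\E_t\int_t^\tau v\le3\,(\eta+R_t^{\theta,\kappa}(\tau))$ for all $\tau\ge t$.
\end{itemize}
The \emph{cost} of a solver is the largest expected number of steps of either routine on any input. Here, a simulator call together with $O(n)$ operations on the resulting path counts as one step.

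\begin{proposition}\label{prop:solver}
There is an absolute constant $a$ such that, for all $\eta,\kappa>0$ and $\theta\ge0$ with $\mu:=128/(\eta\kappa^3)\ge2$, there is an $(\eta,\kappa,\theta)$-solver of cost at most $\mu^a$.
\end{proposition}

Theorem~\ref{thm:stopping} follows by taking $\theta=0$ and $\eta=\kappa=\eps/3$, since then $\E|\hat Y-Y^0_t|\le2\eta+\kappa=\eps$.

\subsection{The recursive construction}\label{subsec:construction}

\paragraph{Base cases.} If $\theta+\kappa\ge2$, take $\hat Y=0$ and $v=(1+\theta)/\eta$. Accuracy holds because $Y^{\theta+\kappa}=0$. Stopping at the first point loses at most $(1+\theta)/v=\eta$ in expectation, which gives safety. Sparsity holds because $R^{\theta,\kappa}_t(\tau)\ge(\theta+\kappa-1)\E_t[\tau-t]$ and $1+\theta\le3(\theta+\kappa-1)$.

If $\theta+\kappa<2$ and $\eta\ge3$, take $\hat Y=0$ and $v=0$. All three properties hold, since $Y^{\theta+\kappa}\le1$ and $c-\theta\ge-3$. From now on, we assume that $\theta+\kappa<2$ and $\eta<3$.

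\paragraph{Subproblems.} Set
\[
\eta_0=\eta/4,\qquad \eta_m=64^m\eta_0,\qquad s_m=2^m\eta_m=128^m\eta_0,
\]
and let $J\ge1$ be the least index with $s_J\ge1$. We use the following routines, obtained recursively:
\begin{itemize}
\item for $0\le m<J$, the sampler of an $(\eta_m,2\kappa,\theta+\kappa)$-solver, whose intensity we call $v_m$;
\item for $1\le m<J$, the estimator $\hat Y_m$ of an $(\eta_m,\kappa/2,\theta)$-solver.
\end{itemize}

\paragraph{Types and states.} Points of \emph{type} $m$ have intensity $2^{-m}v_m$, and different types are independent given the path. The points of type at least $m$ thus have intensity $w_m=\sum_{m\le l<J}2^{-l}v_l$. We write $w=w_0$.

A \emph{state} $x$ consists of a time $t$, the history at $t$, and either the type of a point located at $t$ or the label ``no point''. We denote a state of the latter kind simply by $t$. If $x$ has type at least $m$, let $\nxt_m(x)=x$. Otherwise, let $\nxt_m(x)$ be the state at the first point after $t$ of type at least $m$, along a freshly simulated continuation. To find this point, for each $l\ge m$ we run the sampler of $v_l$ repeatedly along the continuation, retaining each point with probability $2^{-l}$, until one is retained. We then take the earliest of the retained points.

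\paragraph{Corrections.} Fix the constants $A=10^{30}$ and $K=10^7$, and let $\clip_b$ be the projection onto $[-b,b]$. Given estimators $\hat\Phi$ and $\hat G$, the \emph{level-$m$ correction of $\hat\Phi$ towards $\hat G$} is the estimator that, at a state $x$, averages $A$ independent copies of
\begin{equation}\label{eq:correction}
\hat\Phi(x)+\clip_{5s_{m+1}}\big(\hat G(y)-\hat\Phi(y)\big),\qquad y=\nxt_m(x).
\end{equation}
Every call uses fresh randomness. The estimator $\hat G$ is run on the time and history of $y$, ignoring its type.

\begin{algobox}
\textbf{The $(\eta,\kappa,\theta)$-solver}
\begin{enumerate}
\item \textbf{Control variates.} At time $t$, let $\hat\Phi_J$ be the average of $\int_t^1(C-\theta)$ over $A$ simulated continuations. For $m=J-1,\ldots,1$, let $\hat\Phi_m$ be the level-$m$ correction of $\hat\Phi_{m+1}$ towards $\hat Y_m$.
\item \textbf{Bellman steps.} With $b=5s_1=640\eta_0$, let $\hat\Psi_0=\hat\Phi_1-b$. For $j=1,\ldots,K$, let $\hat\Psi_j$ be the level-$0$ correction of $\hat\Phi_1$ towards $(\hat\Psi_{j-1})^+$.
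\item \textbf{Estimator.} Return $\hat Y=\hat\Psi_K(t)$.
\item \textbf{Sampler.} Let $\xi=\eta_0/100$. Generate the points of $w$ after $t$ one at a time along the given path. At each point, run $\hat\Psi_K$ on its time and history, and accept it with probability $\min\{1,(\hat\Psi_K^-+\xi)/(2\eta_0)\}$. Return the first accepted point.
\end{enumerate}
\end{algobox}

The acceptance tests are independent given the path, and each depends only on the history at its own point. The accepted points therefore have intensity $v=qw$, where $q_t$ is the mean acceptance probability at time $t$.

\subsection{Proof of Proposition~\ref{prop:solver}: High-level overview}\label{subsec:overview}

We assume inductively that the subproblem solvers are correct; Section~\ref{subsec:prooftime} shows that the recursion terminates. Let $\Phi_m$ and $\Psi_j$ be the means of $\hat\Phi_m$ and $\hat\Psi_j$, and abbreviate
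\[
\Ylow=Y^{\theta+\kappa/2},\qquad Z=Z^{w,\theta},\qquad Z'=Z^{w,\theta+\kappa}.
\]

\paragraph{What the subproblems provide.} The intensity $v_m$ is $(\eta_m,\theta+\kappa)$-safe. By Lemma~\ref{lem:poisson}(d) with $\eta'=s_m$, followed by part (c), $w_m$ is $(2s_m,\theta+\kappa)$-safe. Also, $w\ge v_0$ is $(\eta_0,\theta+\kappa)$-safe, so
\begin{equation}\label{eq:Zbounds}
Y^\theta-\eta_0\le Z\le Y^\theta,\qquad Y^{\theta+\kappa}-\eta_0\le Z'\le Y^{\theta+\kappa}.
\end{equation}
Summing the sparsity bounds of the intensities $v_m$ with weights $2^{-m}$ gives
\begin{equation}\label{eq:wsparse}
\E_t\int_t^\tau w~\le~6\Big(1+R_t^{\theta+\kappa,2\kappa}(\tau)/\eta_0\Big).
\end{equation}

\paragraph{The four steps.} First, the control variates have very small variance, and their means behave like a coarse value function.

\begin{lemma}\label{lem:cv}
Let $1\le m\le J$, and let $x$ be a state at time $t$.
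\begin{enumerate}
\item[(a)] The standard deviation of $\hat\Phi_m(x)$ is at most $10^{-10}s_{m-1}$.
\item[(b)] If $0\le m'\le m$ and $y=\nxt_{m'}(x)$ has time $\sigma$, then $\Phi_m(x)=\E[\int_t^\sigma(c-\theta)+\Phi_m(y)]$.
\item[(c)] $\Ylow_t-4s_m\le\Phi_m(x)\le Y_t^\theta+4s_m$.
\end{enumerate}
\end{lemma}

Second, the Bellman steps reduce the error to a small fraction of $\eta_0$. Third, thinning with such estimates keeps the sparsity constant from growing. Last, the recursion has polynomial cost.

\begin{lemma}\label{lem:bellman}
$\E(Z'_t-\hat\Psi_K(t))^+\le\xi$ and $\E(\hat\Psi_K(t)-Z_t)^+\le\xi$.
\end{lemma}

\begin{lemma}\label{lem:thin}
The intensity $v$ satisfies the safety and sparsity requirements.
\end{lemma}

\begin{lemma}\label{lem:time}
The recursion terminates, and the solver has cost at most $\mu^a$ for an absolute constant $a$.
\end{lemma}

\paragraph{Concluding the proof.} Accuracy follows from Lemma~\ref{lem:bellman} and \eqref{eq:Zbounds}, because $\eta_0+\xi\le\eta$. Lemmas~\ref{lem:thin} and~\ref{lem:time} give the remaining claims of Proposition~\ref{prop:solver}.

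\subsection{Proof of Lemma~\ref{lem:cv}: The control variates}\label{subsec:proofcv}

We will use the following inequality, valid for all reals $g,\phi,\hat\phi$ and $d\ge0$:
\begin{equation}\label{eq:clip}
\min\{g,\phi+d\}-|\hat\phi-\phi|~\le~\phi+\clip_d(g-\hat\phi)~\le~\max\{g,\phi-d\}+|\hat\phi-\phi| .
\end{equation}
It holds because $\phi+\clip_d(g-\phi)$ is the projection of $g$ onto $[\phi-d,\phi+d]$, and $\clip_d$ is $1$-Lipschitz.

We proceed by downward induction on $m$. For $m=J$, each sample has variance at most $1\le s_J^2$, which gives (a). Part (b) holds since $\Phi_J(x)=\E_t\int_t^1(c-\theta)$. Part (c) follows from $-3\le\Phi_J\le Y^\theta$ and $\Ylow\le1$. Now let $m<J$.

\paragraph{Variance.} The two summands in \eqref{eq:correction} are independent. The first has variance at most $s_m^2$, and the second is bounded by $640s_m$. One copy thus has standard deviation at most $641s_m\le10^5s_{m-1}$, and averaging $A$ copies gives (a).

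\paragraph{The martingale identity.} Let $y=\nxt_m(x)$, and let $\Delta(y)$ be the mean of the clipped term in \eqref{eq:correction} given $y$. Since $\nxt_m(y)=y$, we have $\Phi_m(y)=\Phi_{m+1}(y)+\Delta(y)$. By (b) for $\Phi_{m+1}$,
\[
\Phi_m(x)~=~\Phi_{m+1}(x)+\E[\Delta(y)]~=~\E\Big[\int_t^\sigma(c-\theta)+\Phi_m(y)\Big].
\]
This is (b) for $m'=m$. For $m'<m$, the points are memoryless given the path, so moving first to $\nxt_{m'}(x)$ and then applying $\nxt_m$ has the same law as applying $\nxt_m$ directly. The tower property then gives (b).

\paragraph{The bounds.} Suppose first that $x$ has type at least $m$. Apply \eqref{eq:clip} with $g=\hat Y_m$, $\phi=\Phi_{m+1}(x)$, and $d=5s_{m+1}$. By induction, $\phi+d\ge\Ylow_t$ and $\phi-d\le Y_t^\theta$. The accuracy of $\hat Y_m$ contributes an error of at most $\eta_m\le s_m$, and the noise of $\hat\Phi_{m+1}$ contributes at most $s_m$. Hence
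\[
\Ylow_t-2s_m~\le~\Phi_m(x)~\le~Y^\theta_t+2s_m .
\]
For any other state, we substitute these bounds into (b) with $m'=m$. The upper bound in (c) follows from \eqref{eq:dp}. For the lower bound, let $\tilde Z=Z^{w_m,\theta+\kappa/2}$. By Lemma~\ref{lem:poisson}, $\tilde Z^+\le\Ylow$ and $\tilde Z\ge\Ylow-2s_m$, and
\[
\Phi_m(x)~\ge~\E_t\Big[\int_t^\sigma\Big(c-\theta-\frac\kappa2\Big)+\tilde Z_\sigma^+\Big]-2s_m~=~\tilde Z_t-2s_m~\ge~\Ylow_t-4s_m .
\]

\subsection{Proof of Lemma~\ref{lem:bellman}: The Bellman steps}\label{subsec:proofbellman}

Let $\nu=10^{-10}\eta_0$. The estimators $\hat\Phi_1$ and $\hat\Psi_j$ have standard deviation at most $\nu$, by Lemma~\ref{lem:cv}(a) and the same variance calculation. By Lemma~\ref{lem:cv}(c) and \eqref{eq:Zbounds}, at every state,
\begin{equation}\label{eq:phi1}
\Phi_1+b\ge\Ylow\qquad\text{and}\qquad\Phi_1-b\le Y^\theta-s_1\le Z .
\end{equation}
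Let $y=\nxt_0(t)$, with time $\sigma$. For $j\ge1$, Lemma~\ref{lem:cv}(b) gives
\begin{equation}\label{eq:psi}
\Psi_j(t)~=~\E_t\Big[\int_t^\sigma(c-\theta)+g_j(y)\Big],
\end{equation}
where $g_j(y)$ is $\Phi_1(y)$ plus the mean of the clipped term given $y$. By \eqref{eq:clip} and \eqref{eq:phi1},
\begin{equation}\label{eq:g}
\min\{\Psi_{j-1}(\sigma)^+,\Ylow_\sigma\}-2\nu~\le~g_j(y)~\le~\max\{\Psi_{j-1}(\sigma)^+,Z_\sigma\}+2\nu .
\end{equation}

\paragraph{Upper bound.} We have $\Psi_0\le Z$ by \eqref{eq:phi1}. If $\Psi_{j-1}\le Z+2(j-1)\nu$, then $g_j(y)\le Z_\sigma^++2j\nu$, and Lemma~\ref{lem:poisson}(a) gives $\Psi_j\le Z+2j\nu$. Hence $\Psi_K\le Z+2K\nu=Z+\eta_0/500$.

\paragraph{Lower bound.} Let $\tau$ be the first point of $w$ after $t$ at which $Z'<0$, and let $d_t=\E_t[\tau-t]$. Let $\pi_j(t)$ be the probability that $(t,\tau)$ contains at least $j$ points. By Lemma~\ref{lem:poisson}(b),
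\[
\Xi_t~:=~\E_t\int_t^\tau\Big(c-\theta-\frac\kappa2\Big)~=~Z'_t+\frac{\kappa d_t}2,\qquad\text{and clearly}\quad\Xi_t\le\Ylow_t .
\]
We claim that
\begin{equation}\label{eq:lower}
\Psi_j(t)~\ge~\Xi_t-2b\,\pi_j(t)-2j\nu .
\end{equation}
For $j=0$, this holds because $\pi_0=1$ and $\Psi_0\ge\Ylow-2b$. Let $j\ge1$. If $\sigma=\tau$, then \eqref{eq:g} gives $g_j(y)\ge-2\nu$. If $\sigma<\tau$, then \eqref{eq:g}, the induction hypothesis, and $\Xi\le\Ylow$ give $g_j(y)\ge\Xi_\sigma-2b\,\pi_{j-1}(\sigma)-2j\nu$. Substituting into \eqref{eq:psi} and adding the tax $\kappa/2$,
\[
\Psi_j(t)~\ge~\E_t\Big[\int_t^\sigma\Big(c-\theta-\frac\kappa2\Big)+\ind\{\sigma<\tau\}\big(\Xi_\sigma-2b\,\pi_{j-1}(\sigma)\big)\Big]-2j\nu ,
\]
and the right-hand side equals that of \eqref{eq:lower}.

It remains to bound $\pi_K$, and here we use sparsity. By \eqref{eq:Zbounds},
\[
R_t^{\theta+\kappa,2\kappa}(\tau)~=~Y_t^{\theta+\kappa}-Z'_t+2\kappa d_t~\le~\eta_0+2\kappa d_t .
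\]
So by \eqref{eq:wsparse}, the expected number of points in $(t,\tau]$ is at most $12(1+\kappa d_t/\eta_0)$. Markov's inequality gives
\[
2b\,\pi_K(t)~\le~\frac{15360}{K}\,(\eta_0+\kappa d_t)~\le~\frac{\eta_0+\kappa d_t}{500}.
\]
The term $\kappa d_t/2$ in $\Xi_t$ absorbs the part that grows with $d_t$, and \eqref{eq:lower} yields $\Psi_K\ge Z'-\eta_0/250$. Since $\eta_0/250+\nu\le\xi$, both claims of the lemma follow.

\subsection{Proof of Lemma~\ref{lem:thin}: Thinning}\label{subsec:proofthin}

By definition, $2\eta_0q=\E\min\{2\eta_0,\hat\Psi_K^-+\xi\}$. We have $Z^-+\xi\le2\eta_0$, and
\[
Z^--(\hat\Psi_K-Z)^+~\le~\hat\Psi_K^-~\le~(Z')^-+(Z'-\hat\Psi_K)^+ .
\]
Together with Lemma~\ref{lem:bellman}, this gives
\begin{equation}\label{eq:q}
Z^-~\le~2\eta_0q~\le~(Z')^-+2\xi .
\end{equation}

\paragraph{Safety.} By the left inequality in \eqref{eq:q} and Lemma~\ref{lem:poisson}(d), the intensity $v=qw$ is $(3\eta_0,\theta)$-safe, and $3\eta_0\le\eta$.

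\paragraph{Sparsity.} Fix $\tau\ge t$, and let $R=R_t^{\theta,\kappa}(\tau)$. Equation \eqref{eq:Z} for $Z'$, together with $-\eta_0\le Z'\le Y^\theta$, gives
\[
\E_t\int_t^\tau w\,(Z')^-~=~Z'_t-\E_tZ'_\tau-\E_t\int_t^\tau(c-\theta-\kappa)~\le~\eta_0+R .
\]
By \eqref{eq:R}, we have $R_t^{\theta+\kappa,2\kappa}(\tau)\le R+2\kappa\,\E_t[\tau-t]\le3R$. Combining \eqref{eq:q} and \eqref{eq:wsparse},
\[
\eta\,\E_t\int_t^\tau v~\le~2\Big(\eta_0+R+12\xi\,(1+3R/\eta_0)\Big)~=~2.24\,\eta_0+2.72\,R~\le~3(\eta+R).
\]

\subsection{Proof of Lemma~\ref{lem:time}: The running time}\label{subsec:prooftime}

\paragraph{Depth.} The solver behind $v_m$ has parameter $\mu'=2^{-1-6m}\mu$. The solver behind $\hat Y_m$, where $m\ge1$, has parameter $\mu'=2^{5-6m}\mu$. In both cases,
\[
2~\le~\mu'~\le~2^{-(m+1)/2}\mu\qquad\text{and}\qquad\mu'\le\mu/2,
\]
where the lower bound holds because $\eta_m<1$ and $2\kappa<4$. So the recursion terminates. Also, $128^{J-1}<4/\eta<\mu/4$, which implies $J\le\log_2\mu$.

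\paragraph{Number of calls.} One run of $\hat\Phi_m$, for $m<J$, makes $2A$ calls to $\hat\Phi_{m+1}$, $A$ calls to $\hat Y_m$, and $A$ calls to $\nxt_m$. One call to $\nxt_m$ makes at most $2^l$ calls in expectation to the sampler of $v_l$, for each $l\ge m$. A run of $\hat\Phi_1$ therefore makes at most $(2A)^m$ calls to $\hat Y_m$, and at most $2(4A)^m$ expected calls to the sampler of $v_m$.

Since $A$ and $K$ are constants, a run of $\hat\Psi_K$ makes $O(1)$ calls to $\hat\Phi_1$ and to $\nxt_0$. Our sampler accepts each point with probability at least $\xi/(2\eta_0)=1/200$, whatever the path and the earlier outcomes, so it tests at most $200$ points in expectation. Consequently, there is an absolute constant $B\ge2$ such that either routine makes at most $B^{m+1}$ expected calls to the two solvers of index $m$, and at most $B^J$ other steps.

\paragraph{Total cost.} The cost of a solver bounds its expected work on every input. By induction, our solver has cost at most
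\[
B^J+\sum_{m\ge0}B^{m+1}\big(2^{-(m+1)/2}\mu\big)^a~\le~\mu^{\log_2B}+\mu^a\sum_{m\ge0}\big(B\,2^{-a/2}\big)^{m+1}.
\]
For $a\ge2\log_2(3B)$, each of the two terms is at most $\mu^a/2$. The base cases take $O(1)$ steps, which is at most $\mu^a$ when $a$ is large enough.

\section{The Inventory Policies}\label{sec:policy}

We now prove Theorem~\ref{thm:main} by constructing target levels that satisfy \eqref{eq:target}. Additive estimates alone do not suffice, since $V_t(u)$ can be far smaller than the cost of a wrong decision. We therefore confine the target to a range in which mistakes are affordable. Sections~\ref{subsec:plain} and~\ref{subsec:conditioned} treat the two settings, and Section~\ref{subsec:tight} gives a lower bound. We fix a period $t$ and its history throughout.

\paragraph{Searching over labels.} Given integers $\ell\le\ell'$ and a tolerance $\zeta$, say that $u$ \emph{passes} if an estimate of $Y_t(u)$ with error $\zeta$ is at most $\zeta$. Declare that $\ell$ passes and that $\ell'+1$ fails. Binary search then finds a passing index $B^\circ$ such that $B^\circ+1$ fails, using $O(\log(2M))$ estimates. Choose their confidence so that all are accurate with probability at least $1-\delta$. On this event, the monotonicity of $Y_t(\cdot)$ gives
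\begin{equation}\label{eq:search}
Y_t(u)\le2\zeta\ \text{ for }\ell<u\le B^\circ,\qquad Y_t(u)>0\ \text{ for }B^\circ<u\le\ell'.
\end{equation}
We call this procedure $\textsc{Search}(\ell,\ell',\zeta,\delta)$.

\subsection{Proof of Theorem~\ref{thm:main}(a): A plain simulator}\label{subsec:plain}

Scale the rates to lie in $[1,\chi]$. By \eqref{eq:regrets}, $Y_t(u)/\chi$ is the value of a stopping problem with increments $C_s(u)/\chi\in[-1,1]$. So Theorem~\ref{thm:stopping} provides the estimates, and the following policy has the claimed running time.

\begin{algobox}
\textbf{The target level under a plain simulator}

Set $k=1+\lceil2n\chi\ln(2n\chi/\gamma)\rceil$, $\zeta=\gamma/8$, and $\delta=\gamma/(2n\chi k)$.
\begin{enumerate}
\item Draw $k$ samples of $D_{[t+L]}$ given $\Hist_t$. Let $d_{\min}$ and $d_{\max}$ be the smallest and the largest.
\item Independently, compute $B^\circ=\textsc{Search}(0,M,\zeta,\delta)$.
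\item Let $B_t$ be the projection of $B^\circ$ onto $[d_{\min},d_{\max}]$.
\end{enumerate}
\end{algobox}

\paragraph{Performance analysis.} Fix $u$, and let $H=H_{t,t+L}(u)$. Since cumulative demand is nondecreasing,
\[
H\le\alpha_t\le n\chi H,\qquad 1-H\le\beta_t\le\chi(1-H),\qquad V_t\ge H(1-H).
\]
At most one of $Y_t$ and $W_t$ is positive, so we verify \eqref{eq:target} in three cases.
\begin{itemize}
\item \emph{When $0<Y_t\le2\zeta$.} By \eqref{eq:facts}, $\alpha_t>\beta_t$, and hence $\alpha_t\ge\frac12$. Thus $V_t=\alpha_t-Y_t\ge\frac14$, and $Y_t\le\gamma V_t$.

\item \emph{When $Y_t>2\zeta$.} Again $\alpha_t\ge\frac12$, so $H\ge\frac1{2n\chi}$. The event $B_t\ge u$ requires either $d_{\min}\ge u$, or both $d_{\max}\ge u$ and a failure of \eqref{eq:search}. Therefore,
\[
Y_t\Pr[B_t\ge u]~\le~n\chi H\big((1-H)^k+k(1-H)\delta\big)~\le~n\chi\Big(\big(1-\tfrac1{2n\chi}\big)^{k-1}+k\delta\Big)V_t~\le~\gamma V_t .
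\]

\item \emph{When $W_t>0$.} Here $c_t<0$, so $\beta_t>H$. Hence $\beta_t\ge\frac12$ and $1-H\ge\frac1{2\chi}$. As $Y_t=0$, the event $B_t<u$ requires either $d_{\max}<u$, or both $d_{\min}<u$ and a failure of \eqref{eq:search}. Therefore,
\[
W_t\Pr[B_t<u]~\le~\chi(1-H)\big(H^k+kH\delta\big)~\le~\chi\Big(\big(1-\tfrac1{2\chi}\big)^{k-1}+k\delta\Big)V_t~\le~\gamma V_t .
\]
\end{itemize}
Lemma~\ref{lem:target} completes the proof.

\subsection{Proof of Theorem~\ref{thm:main}(b): A conditioned simulator}\label{subsec:conditioned}

\paragraph{Relative estimates.} We first show how to estimate $Y_t(u)/\alpha_t(u)$ for a label with $\alpha_t>\beta_t$. Consider a process that starts at $\Hist_t$ and is either alive or dead. Once dead, all of its increments are $0$. It dies upon reaching a history with $\alpha_s\le\beta_s$. At any other history $\Hist_s$, it has increment $c_s/\alpha_s$, which lies in $[-1,1]$ because $-\beta_s\le c_s\le\alpha_s$. It then draws $r\in\{s+L,\ldots,T\}$ with probability $h_rH_{s,r}(u)/\alpha_s$. If $r=s+L$, it dies. Otherwise, it moves to a history $\Hist_{s+1}$ drawn conditional on $D_{[r]}<u$.

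By Bayes' rule, the density of this move with respect to the original transition law is
\[
\sum_{r>s+L}\frac{h_rH_{s,r}(u)}{\alpha_s}\cdot\frac{H_{s+1,r}(u)}{H_{s,r}(u)}~=~\frac{\alpha_{s+1}}{\alpha_s},
\]
where terms with $H_{s,r}(u)=0$ are omitted. Recall that $Y_s=0$ whenever $\alpha_s\le\beta_s$. Dividing \eqref{eq:regrets} by $\alpha_s$ and using backward induction, the stopping value of the new process is $Y_t/\alpha_t$. Since we can simulate this process, Theorem~\ref{thm:stopping} estimates $Y_t(u)$ within $\zeta'\alpha_t(u)$ in time $\mathrm{poly}(T,\frac1{\zeta'},\log\frac1\delta)$.

\begin{algobox}
\textbf{The target level under a conditioned simulator}
\begin{enumerate}
\item By binary search, find the largest label $\ell$ with $\alpha_t(\ell)\le\beta_t(\ell)$, or set $\ell=0$ if there is none.
\item Likewise, find the largest label $\ell'>\ell$ with $\beta_t(\ell')>\gamma\alpha_t(\ell')$. If there is none, set $B_t=\ell'=\ell$.
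\item Otherwise, set $B_t=\textsc{Search}(\ell,\ell',\zeta,\delta)$, with $\zeta=\gamma^2\alpha_t(\ell')/4$ and $\delta=\gamma^2/2$.
\end{enumerate}
\end{algobox}

\paragraph{Performance analysis.} Each tested label has $\beta_t(u)<\alpha_t(u)\le\alpha_t(\ell')$, so relative accuracy $\zeta'=\gamma^2/4$ suffices and the running time is as claimed. We verify \eqref{eq:target} using \eqref{eq:facts}.
\begin{itemize}
\item \emph{When $u\le\ell$.} The unit is surely ordered, and $Y_t(u)=0$.
\item \emph{When $u>\ell'$.} The unit is surely not ordered, and $W_t(u)\le\gamma\alpha_t(u)\ind\{V_t(u)=\alpha_t(u)\}\le\gamma V_t(u)$.
\item \emph{When $\ell<u\le\ell'$.} Here $V_t(u)\ge\beta_t(u)\ge\beta_t(\ell')>\gamma\alpha_t(\ell')$, and both regrets are at most $\alpha_t(\ell')$. By \eqref{eq:search}, the left side of \eqref{eq:target} is at most $2\zeta+\delta\alpha_t(\ell')=\gamma^2\alpha_t(\ell')\le\gamma V_t(u)$.
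\end{itemize}
Lemma~\ref{lem:target} again completes the proof.

\paragraph{Stationary rates.} If the values $H_{s,r}(u)$ are available at all histories, the moves above can be drawn from a plain simulator by rejection. Each move takes at most $\sum_rh_r/\alpha_s$ trials in expectation. For constant rates $h,p>0$, the inequalities $\alpha_s\ge hH_{s,s+L}$ and $\alpha_s>p(1-H_{s,s+L})$ bound this number by $T(1+h/p)$. In the usual case $p\ge h$, the running time is thus again independent of the rates.

\subsection{The dependence on the rates}\label{subsec:tight}

With only a plain simulator, even factor $\frac32$ requires $\Omega(\chi)$ calls. Take $T=M=1$, $L=0$, $h_1=1$, and $p_1=\chi\ge8$. If $D_1=0$ surely, then $\opt=0$, so the policy must not order. Let $N$ be its expected number of calls on this instance; with probability at least $\frac12$, it makes at most $2N$ calls. If instead $D_1=1$ with probability $4/\chi$, then $\opt\le1$. On this second instance, with probability at least $\frac12(1-8N/\chi)$, the policy sees only zeros and does not order, at an expected cost of $4$. Hence $2(1-8N/\chi)\le\frac32$, that is, $N\ge\chi/32$.

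\section{The Exact Factor for the Observed-History Oracle}\label{sec:oracle}

This section proves Theorem~\ref{thm:oracle}. When $n=1$, ordering the labels with $\alpha_1(u)\le\beta_1(u)$ is optimal and $\lambda_1=1$. So we assume that $n\ge2$, and write $\lambda=\lambda_n>1$.

\subsection{Policy description and analysis}

We keep the common threshold and the potential argument of \citet[Sections 3 and 4]{segev2026}, and replace his additive clock by a multiplicative one. Let $r_t(u)=\min\{1,\beta_t(u)/\alpha_t(u)\}$, with $0/0=0$ and $x/0=\infty$ for $x>0$. Define
\[
y_0(u)=\lambda-1,\qquad y_t(u)=\min\Big\{\lambda,\ \frac{y_{t-1}(u)}{1-r_t(u)}\Big\}.
\]
The policy draws $\rho$ uniformly from $(\lambda-1,\lambda)$ once, and orders unit $u$ in the first period with $y_t(u)\ge\rho$. Since $y_t(u)$ is nonincreasing in $u$ and nondecreasing in $t$, the ordered labels form a growing prefix. Evaluating $y_t(u)$ takes $O(T^2)$ operations, so binary search in each period gives a total of $O(T^3\log M)$.

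\paragraph{Stage charges.} Fix $u$, and let $\delta_t=1-y_{t-1}/y_t$. Then $0\le\delta_t\le r_t$, so $\alpha_t\delta_t\le\beta_t$. Averaged over $\rho$, the charge in period $t$ is
\[
\alpha_t(y_t-y_{t-1})+\beta_t(\lambda-y_t)~=~\lambda\alpha_t\delta_t .
\]
This identity is immediate if $y_t=\lambda$. Otherwise $\delta_t=r_t<1$ and $\beta_t=r_t\alpha_t$, and it follows by substitution.

\paragraph{The potential.} We have $\prod_t(1-\delta_t)=y_0/y_n\ge1-\frac1\lambda=(1-\frac1n)^n$. By the inequality of arithmetic and geometric means, $\sum_t\delta_t\le1$ on every path. Let $\phi_t=(1-\sum_{s<t}\delta_s)\alpha_t$. Since $\delta_t$ is known in period $t$ and $(\alpha_t)$ is a supermartingale, $\phi_t-\E[\phi_{t+1}\mid\Hist_t]\ge\alpha_t\delta_t$. For any stopping time $S$, multiplying by $\ind\{S\le t\}$ and summing over $t$ gives $\E\sum_{t\ge S}\alpha_t\delta_t\le\E\phi_S\le\E\alpha_S$. Therefore,
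\[
\E\sum_{t\in[n]}\lambda\alpha_t\delta_t~\le~\lambda\cdot\E\Big[\sum_{t<S}\beta_t+\alpha_S\Big].
\]
Taking $S$ to be optimal for unit $u$ and summing over labels, Lemma~\ref{lem:segev} shows that our expected cost is at most $\lambda\cdot\opt$.

\subsection{Tight example}

\paragraph{Instance construction.} Let $L=0$, $T=n$, $M=1$, and $\eps\in(0,\frac12)$. Set $p_t=1/\eps$ for all $t$, $h_n=1$, and $h_t=0$ for $t<n$. A single unit of demand occurs in a random period $X$. Here, $\Pr[X=t]=\eps/n$ for $t<n$, $\Pr[X=n]=\eps$, and otherwise $X=\infty$, meaning that there is no demand.

We define $n$ instances that share this law and differ only in their signals. In instance $j<n$, the value of $X$ is revealed at the start of period $j+1$, and earlier signals are uninformative. In instance $n$, all signals are uninformative. Up to period $j$, observations and oracle answers are the same in instances $j$ and $n$.

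\paragraph{The optimal policy.} In instance $j<n$, one can order in period $X+1$ if $X\le j$, in period $X$ if $j<X\le n$, and never otherwise. This costs $\Pr[X\le j]/\eps=j/n$. In instance $n$, ordering at once costs at most $1$. So $\opt\le j/n$ in instance $j$, for every $j\in[n]$.

\paragraph{An arbitrary policy.} Let $S$ be the first period in which the policy orders in instance $n$, when no demand has been observed. Set $S=n$ if it never does. Then $S$ depends only on the policy's own randomness. Count the holding cost when $X=\infty$, and the backlog cost of period $X$. Given $S$, the expected cost in instance $j$ is at least $(1-2\eps)f(S,j)/n$, where
\[
f(S,j)~=~\min\{j,S-1\}+n\cdot\ind\{j\ge S\}.
\]
This bound also holds for $j=n$ when the policy never orders, since it then pays at least $\frac{n-1}{n}+1$.

Now draw $j\in[n]$ with $\Pr[j\ge t]=(1-\frac1n)^{t-1}$ for $t\in[n]$. For every $S$,
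\[
\E_j f(S,j)~=~\sum_{t<S}\big(1-\tfrac1n\big)^{t-1}+n\big(1-\tfrac1n\big)^{S-1}~=~n,\qquad\text{while}\qquad\E[j]~=~\frac n{\lambda_n}.
\]
Hence, on some instance, the policy costs at least $(1-2\eps)\lambda_n\cdot\opt$. Letting $\eps\to0$ proves the lower bound. The argument still applies if the oracle returns the full conditional joint law of future demands, because what the policy lacks is knowledge of how its forecasts will evolve.

\section{Concluding Remarks}\label{sec:conclusions}

\paragraph{The degree of the polynomial.} We made no attempt to optimize constants, and the exponent in Theorem~\ref{thm:stopping} is driven by the number $K$ of nested Bellman steps. What is the true exponent of $1/\eps$ for optimal stopping from a simulator? In particular, is this problem harder than estimating a single expectation?

\paragraph{Interacting units.} Capacities and setup costs couple the stopping problems of different units, so Lemma~\ref{lem:target} no longer applies. Can the two-tolerance recursion be run directly on the ordering decisions of these models? The capacitated model, whose costs remain convex, is a natural first case.

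\end{document}
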